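\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Sc}{\mathcal S}

\title[The diameter of a Type I mean curvature flow]{The intrinsic diameter of a Type I mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed mean curvature flows of any dimension and codimension whose mean curvature grows at most at the Type I rate. We prove that the intrinsic diameter stays bounded up to the singular time, and that the induced metrics converge in the Gromov--Hausdorff sense to a compact geodesic space. In particular, the bounded diameter conjecture holds for every Type I flow.

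\smallskip
\noindent\emph{Mathematics subject classification (2020).} Primary 53E10; Secondary 53C23, 28A75.
\end{abstract}

\maketitle

\section{Introduction}

A smooth family of immersions $F_t:M^n\to\R^N$, $t\in[-T,0)$, of a closed connected manifold is a mean curvature flow if
\begin{equation}
\frac{\partial}{\partial t}F_t=H,
\end{equation}
where $H$ is the mean curvature vector. We write $d_t$ for the distance function of the induced metric $g(t)$. The flow is of \emph{Type I} if its second fundamental form is bounded by a multiple of $|t|^{-1/2}$. We will only need a weaker condition.

\begin{definition}
The flow has Type I mean curvature, with constant $\Lambda$, if
\begin{equation}\label{typeI}
\sup_M|H(\cdot,t)|\leq\frac{\Lambda}{\sqrt{|t|}}\qquad\text{for all }t\in[-T,0).
\end{equation}
\end{definition}

By the maximum principle $F_t(M)$ stays in a fixed ball. This says nothing about $d_t$, since a thin part of the submanifold could become longer and longer by winding at many scales. The \emph{bounded diameter conjecture} asserts that $\diam(M,d_t)$ nevertheless remains bounded as $t\to0$. It is the counterpart of a conjecture of Perelman for the Ricci flow, on which see \cite{Gia} and \cite{FL} in dimension three.

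Gianniotis and Haslhofer \cite{GH} prove the conjecture for two-convex hypersurfaces, and Du \cite{Du} for embedded hypersurfaces with only neck and conical singularities. Huang and Jiang \cite{HJ} prove it for all embedded surfaces in $\R^3$. In these situations the singular set is at most one-dimensional, and the arguments use detailed information on cylindrical singularities. A natural tool there is Topping's estimate \cite{Topping} of the diameter by $C(n)\int|H|^{n-1}$.

Larger singular sets behave differently. When the product $S^{n-k}\times S^k\subset\R^{n+2}$ collapses onto its second factor, the integral of $|H|^{n-1}$ is of order $|t|^{(1-k)/2}$, which is unbounded for $k\geq2$. Thus one has to find short paths inside the region of high curvature. Moreover, in general the tangent flows are not classified, nor known to be unique, and under (\ref{typeI}) they need not be smooth or of multiplicity one.

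Our main result requires no information of this kind. Recall that the entropy of Colding and Minicozzi \cite{CM} is the supremum of the Gaussian areas over all centres and scales. It is finite for every closed immersion.

\begin{theorem}\label{main}
Let $F_t:M^n\to\R^N$, $t\in[-T,0)$, be a mean curvature flow of a closed connected manifold. Suppose that (\ref{typeI}) holds and that the entropy of $F_{-T}$ is at most $\lambda_0$. Then there is $C=C(n,N,\Lambda,\lambda_0)$ such that
\begin{equation}\label{main_est}
d_t(p,q)\leq C\Big(d_s(p,q)+\sqrt{|s|}\Big)
\end{equation}
for all $p,q\in M$ and $-T\leq s\leq t<0$. In particular, $\sup_{t}\diam(M,d_t)<\infty$.
\end{theorem}

We can also identify the limit of the distances. By (\ref{typeI}), the maps $F_t$ converge uniformly to a continuous map $f:M\to\R^N$. Consider the associated Mazurkiewicz pseudo-distance
\begin{equation}
\delta(p,q)=\inf\{\diam f(\gamma):\ \gamma\text{ is a path in $M$ from $p$ to $q$}\},
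\end{equation}
and let $Z$ be the quotient of $M$ by the relation $\delta(p,q)=0$.

\begin{theorem}\label{convergence}
Under the assumptions of Theorem \ref{main}, $d_t$ converges uniformly on $M\times M$, as $t\to0$, to the pull-back of the length metric $d_0$ which $\delta$ induces on $Z$. The space $(Z,d_0)$ is compact and geodesic, and it is the Gromov--Hausdorff limit of $(M,d_t)$.
\end{theorem}

The proof of Theorem \ref{main} is an induction on the local entropy, a scheme which we borrow from Naber and Valtorta \cite{NV}. It uses the splitting principle of White \cite{White}, see also \cite{CHN}: points of almost maximal Gaussian density lie close to an affine subspace. At each scale there are essentially two possibilities. If $f(M)$ has a nearby point of smaller density, we send the path through that point, and all but a small part of it is handled by the induction hypothesis. If not, $f(M)$ is close to a plane, and the squared tilts of these planes are summable by Huisken's monotonicity formula. We then build a polygon of controlled length, in the spirit of Jones \cite{Jones}, Toro \cite{Toro} and David--Toro \cite{DT}. Assumption (\ref{typeI}) is used throughout, and we do not treat flows which violate it.

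The following consequence covers the classical Type I condition. It shows, for instance, that such a flow cannot collapse onto a snowflake curve.

\begin{corollary}\label{corol}
Every closed connected Type I mean curvature flow in $\R^N$ has uniformly bounded intrinsic diameter and a unique Gromov--Hausdorff limit at the singular time. Any two points of its limit set $f(M)$ are joined in $f(M)$ by a rectifiable curve, with a uniform bound on the length.
\end{corollary}

The paper is organized as follows. Section \ref{prelim} contains area and covering estimates. In Section \ref{cells} we localize the Gaussian density to connected pieces of $M$, in order to tell apart different sheets of the immersion. In Section \ref{splitting} we construct the approximating planes and certain almost radial paths. The theorems are proved in Section \ref{distances}.

\section{Preliminaries}\label{prelim}

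All flows below satisfy the assumptions of Theorem \ref{main}. Constants $C,c>0$, with or without numerical subscripts, depend only on $n,N,\Lambda,\lambda_0$. We write $\tau=-t$, and denote by $\mu_t$ and $B_t(p,r)$ the measure and the open balls of $g(t)$. Euclidean balls are denoted by $B(x,r)$.

\subsection{Area bounds}
Integrating (\ref{typeI}) gives $|F_{-\tau}-f|\leq2\Lambda\sqrt\tau$. Hence $\delta$ is a continuous pseudo-distance, and
\begin{equation}\label{delta_d}
|f(p)-f(q)|\leq\delta(p,q)\leq d_{-\tau}(p,q)+4\Lambda\sqrt\tau.
\end{equation}
We also have
\begin{equation}\label{area}
\mu_t\big(F_t^{-1}(B(x,r))\big)\leq Cr^n,\qquad \mu_{-\tau}\big(B_{-\tau}(p,\sqrt\tau)\big)\geq c\,\tau^{n/2}.
\end{equation}
The first bound holds because the entropy does not increase \cite{Huisken,CM}. For the second, let $v(r)=\mu_{-\tau}(B_{-\tau}(p,r))$. The divergence theorem for the tangential part of $F_{-\tau}-F_{-\tau}(p)$ gives $(n-\Lambda r/\sqrt\tau)v\leq rv'$ for almost every $r$. Thus $e^{\Lambda r/\sqrt\tau}r^{-n}v(r)$ is non-decreasing.

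\begin{lemma}[Covering lemma]\label{covering}
Let $K\geq1$ and $0<s\leq\sqrt T$, and let $\gamma$ be a path from $p$ to $q$ with $\diam f(\gamma)\leq Ks$.
\begin{enumerate}
\item We have $d_{-s^2}(p,q)\leq CK^ns$.
\item Suppose that, for some $t$ and $\ell$, we have $d_t(a,b)\leq\ell$ whenever $a\in\gamma$ and $\delta(a,b)<s$. Then $d_t(p,q)\leq CK^n\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal family of disjoint balls $B_{-s^2}(a_i,s)$ centred on $\gamma$. By (\ref{area}) it has at most $CK^n$ members. The doubled balls cover the connected set $\gamma$, which proves (1).

For (2), take a maximal set of points $a_i\in\gamma$ with mutual $\delta$-distances at least $s$, and put $\sqrt\tau=s/(3+4\Lambda)$. The balls $B_{-\tau}(a_i,\sqrt\tau)$ are disjoint by (\ref{delta_d}), so there are at most $CK^n$ of them. The open sets $\{\delta(a_i,\cdot)<s\}$ cover $\gamma$, and each has $d_t$-diameter at most $2\ell$.
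\end{proof}

\subsection{Gaussian integrals}
Let $\Phi_{x,\tau}=(4\pi\tau)^{-n/2}e^{-|F_{-\tau}-x|^2/4\tau}$, and for an open set $W\subset M$ put
\[
\Theta_W(x,\tau)=\int_W\Phi_{x,\tau}\,d\mu_{-\tau}\leq\lambda_0.
\]
On $W$ we have $|F_{-\tau}-x|^2\geq\frac12\dist(x,f(W))^2-4\Lambda^2\tau$. Together with (\ref{area}), this gives
\begin{equation}\label{upper}
\Theta_W(x,\tau)\leq C\exp\Big(-\frac{\dist(x,f(W))^2}{16\tau}\Big).
\end{equation}
The lower area bound provides a constant $c_0>0$, fixed from now on, such that
\begin{equation}\label{lower}
\Theta_{B_{-\tau}(q,\sqrt\tau)}(x,\tau)\geq c_0\qquad\text{if }|x-f(q)|\leq\sqrt\tau.
\end{equation}

\section{The entropy of a cell}\label{cells}

\begin{definition}
The cell $U(p,r)$ is the connected component of $f^{-1}(B(f(p),r))$ which contains $p$. For $r\leq\sqrt T$, its entropy is
\[
\E(p,r)=\sup\{\Theta_{U(p,r)}(x,\tau):\ x\in\R^N,\ 0<\tau\leq r^2\}.
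\]
\end{definition}

The $\delta$-diameter of $U(p,r)$ is at most $2r$. If $q\in U(p,r)$ and $|f(q)-f(p)|+s\leq r$, then $U(q,s)\subset U(p,r)$ and $\E(q,s)\leq\E(p,r)$. By (\ref{delta_d}), the ball $B_{-\tau}(q,\sqrt\tau)$ lies in $U(q,(2+4\Lambda)\sqrt\tau)$. In particular, $c_0\leq\E\leq\lambda_0$.

\subsection{Monotonicity}
Consider a cell $U=U(p,1)$ with $f(p)=0$. Fix a smooth function $\chi:\R^N\to[0,1]$ which equals $1$ on $B(0,\frac12)$ and is supported in $B(0,\frac34)$. The map $f:U\to B(0,1)$ is proper. Hence there is $\tau_0=\tau_0(\Lambda)\in(0,1)$ such that the functions $\chi\circ F_{-\tau}|_U$, $\tau\leq\tau_0$, are supported in a fixed compact subset of $U$. We denote them simply by $\chi$, and set
\begin{gather*}
\phi_x=H+\frac{(F_{-\tau}-x)^\perp}{2\tau},\\
u(x,\tau)=\int_U\chi\,\Phi_{x,\tau}\,d\mu_{-\tau},\qquad
\D(x,\tau)=\tau\int_U\chi\,|\phi_x|^2\,\Phi_{x,\tau}\,d\mu_{-\tau}.
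\end{gather*}
By (\ref{typeI}) and (\ref{area}), we have $\D\leq C$ and $\tau^{k/2}|\nabla^ku|\leq C$ for $k\leq2$. The parabolic dilations about a point $z$ are generated by
\[
\Sc_z=\tau\partial_\tau+\tfrac12\langle x-z,\nabla_x\rangle.
\]

\begin{lemma}\label{mono_lemma}
Let $x,z\in B(0,\frac14)$ and $\tau\leq\min\{\tau_0,T\}$. Then
\begin{equation}\label{mono}
0\leq\Theta_U(x,\tau)-u(x,\tau)\leq C\tau,\qquad|\tau\partial_\tau u(x,\tau)-\D(x,\tau)|\leq C\tau.
\end{equation}
If $|x-z|\leq K\sqrt\tau$, then there is $C_K$, depending also on $K$, such that
\begin{equation}\label{key}
|\Sc_zu|(x,\tau)+\sqrt\tau\,|\nabla\Sc_zu|(x,\tau)\leq C_K\big(\D(z,\tau)^{1/2}+\tau\big).
\end{equation}
\end{lemma}

\begin{proof}
The weighted form of Huisken's formula \cite{Huisken,Ecker}, and the first variation formula for the field $\chi\Phi_{x,\tau}e$ with $e\in\R^N$, give
\begin{align*}
\partial_\tau u&=\int_U\big(\chi|\phi_x|^2+\dv_MD\chi\big)\Phi_{x,\tau}\,d\mu_{-\tau},\\
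\langle\nabla u,e\rangle&=\int_U\big(\chi\langle\phi_x,e\rangle+\langle D\chi,e^\top\rangle\big)\Phi_{x,\tau}\,d\mu_{-\tau}.
\end{align*}
Where $\chi\neq1$ we have $|F_{-\tau}-x|\geq\frac14$. By (\ref{area}), integrals over this region are $O(\tau)$, together with their $x$-derivatives. This proves (\ref{mono}).

Since $\tau\phi_x+\frac12(x-z)^\perp=\tau\phi_z$, up to an error of the same kind we have
\[
\Sc_zu=\tau\int_U\chi\langle\phi_x,\phi_z\rangle\Phi_{x,\tau}\,d\mu_{-\tau}.
\]
Put $y=(F_{-\tau}-x)/\sqrt\tau$. By (\ref{typeI}), both $\sqrt\tau\,\phi_x\Phi_{x,\tau}$ and $\tau\nabla_x(\phi_x\Phi_{x,\tau})$ are bounded by $C(1+|y|)^2\Phi_{x,\tau}$. Moreover, $\Phi_{x,\tau}\leq e^{K|y|/2+K^2/4}\Phi_{z,\tau}$. Hence the integral of $(1+|y|)^4\Phi_{x,\tau}^2/\Phi_{z,\tau}$ is at most $C_K$, and (\ref{key}) follows from the Cauchy--Schwarz inequality.
\end{proof}

By scaling, (\ref{mono}) implies that every cell satisfies
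\begin{equation}\label{mono_cell}
\Theta_{U(p,r)}(x,\tau)\geq\Theta_{U(p,r)}(x,\tau')-C\tau/r^2
\end{equation}
for $|x-f(p)|<r/4$ and $\tau'\leq\tau\leq\min\{\tau_0r^2,T\}$. Consequently, a cell which carries almost all of a Gaussian integral leaves no room for a second sheet.

\begin{lemma}[One-sheet lemma]\label{sheet}
There is $A_0=A_0(n,N,\Lambda,\lambda_0)\geq1$ with the following property. Suppose that $f(q)$ and $f(q')$ are within distance $\sqrt\tau$ of $z$, and that an open set $W$ contains $U(q,A_0\sqrt\tau)$ and $U(q',A_0\sqrt\tau)$. If
\[
\Theta_{U(q,A_0\sqrt\tau)}(z,\tau')\geq\Theta_W(z,\tau)-c_0/2
\]
for some $\tau'\leq\tau$, then $\delta(q,q')\leq4A_0\sqrt\tau$.
\end{lemma}

\begin{proof}
Let $A_0$ be large. By (\ref{mono_cell}), the first cell contributes at least $\Theta_W(z,\tau)-3c_0/4$ to $\Theta_W(z,\tau)$. By (\ref{lower}), the second contributes at least $c_0$. Hence the two cells intersect.
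\end{proof}

\subsection{Central points and dense points}

\begin{definition}
A normalized cell of level $E\leq\lambda_0$ is a cell $U=U(p,1)$ in a flow with $T\geq1$, such that $f(p)=0$ and $\E(p,1)\leq E$. We then write $X=f(U)$.
\begin{enumerate}
\item A point $z\in B(0,\frac18)$ is $(\eta,s)$-central if $u(z,s^2)\geq E-\eta$.
\item A point $q\in U$ with $|f(q)|\leq\frac1{10}$ is $(\eta,s)$-dense if $\E(q,s)>E-\eta$.
\end{enumerate}
\end{definition}

Note that $X$ is relatively closed in $B(0,1)$, that $E\geq c_0$, and that $u\leq E$. An $(\eta,s)$-dense point is also $(\eta,s')$-dense for $s'>s$. If $z$ is $(\eta,s)$-central and $s^2\leq\tau\leq\tau_0$, then (\ref{mono}) gives
\begin{equation}\label{pinch}
u(z,\tau)\geq E-\eta-C\tau,\qquad\int_{s^2}^{\tau}\D(z,\tau')\frac{d\tau'}{\tau'}\leq\eta+C\tau.
\end{equation}

\begin{lemma}\label{dense}
There is $A=A(n,N,\Lambda,\lambda_0)\geq1$ such that the following holds for $\eta\leq c_0/2$ and $s\leq c$. If $q$ is an $(\eta,s)$-dense point of a normalized cell, then:
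\begin{enumerate}
\item There is an $(\eta+Cs^2,s)$-central point $z$ with $|z-f(q)|\leq As$.
\item Every $q'\in U$ satisfies $\delta(q,q')\leq A\big(|f(q)-f(q')|+s\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $z$ and $\tau'\leq s^2$ with $\Theta_{U(q,s)}(z,\tau')>E-\eta\geq c_0/2$. By (\ref{upper}), $|z-f(q)|\leq C_1s$, where we may take $C_1\geq1$. Then (1) follows from (\ref{mono}).

For (2), put $\sqrt\tau=|f(q)-f(q')|+C_1s$. If $A_0\sqrt\tau\geq\frac14$, it suffices to note that $\delta(q,q')\leq2$. Otherwise Lemma \ref{sheet} applies with $W=U$, because $\Theta_U(z,\tau)\leq E$.
\end{proof}

\section{Splitting at central points}\label{splitting}

\subsection{Limits of the density function}
Let $U_i$ be normalized cells of levels $E_i\to E$, in possibly different flows. Let $x_i\in X_i\cap B(0,\frac18)$ and $\rho_i\to0$. By the bounds of Section \ref{cells}, along a subsequence the functions $u_i(x_i+\rho_iy,\rho_i^2\tau)$ converge to a function $v\leq E$ on $\R^N\times(0,\infty)$. The convergence is locally uniform, as is that of the spatial gradients. We may also assume that $\rho_i^{-1}(X_i-x_i)$ converges to a closed set $Y$ in the local Hausdorff sense. Define the spine
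\[
V=\{y\in\R^N:\ v(y,\tau)=E\text{ for all }\tau>0\}.
\]

\begin{lemma}[Splitting principle]\label{limit}
In this situation the following hold.
\begin{enumerate}
\item $Y=\{y: v(y,\tau)\geq c_0\text{ for all }\tau>0\}$ and $v(y,\tau)\leq Ce^{-\dist(y,Y)^2/16\tau}$.
\item If $z_i$ is $(\eta_i,s_i\rho_i)$-central, where $\eta_i,s_i\to0$, then every limit point of $\rho_i^{-1}(z_i-x_i)$ lies in $V$.
\item If $z\in V$, then $v(z+\kappa(y-z),\kappa^2\tau)=v(y,\tau)$ for all $\kappa>0$.
\item If $V\neq\emptyset$, then $V$ is an affine subspace, and $v$ is invariant under translations parallel to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (\ref{upper}) and (\ref{lower}), and part (2) from (\ref{pinch}). If $z\in V$, then (\ref{mono}) shows that $\D_i(x_i+\rho_iz,\rho_i^2\tau)\to0$ in $L^1_{loc}(0,\infty)$. Integrating (\ref{key}) along the orbits of the dilations about $z$ gives (3).

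Now let $z,z'\in V$. Dilating by $\kappa$ about $z$ and then by $\kappa^{-1}$ about $z'$ amounts to translating by $(1-\kappa^{-1})(z'-z)$. Hence $v$ is invariant under translation by all real multiples of $z'-z$, which gives (4).
\end{proof}

\subsection{Approximating planes}
Fix $R_0$ so large that the right hand side of (\ref{upper}) is at most $c_0/2$ at distance $(R_0-1)\sqrt\tau$. In a normalized cell we put
\begin{gather*}
w_{z,\rho}(y)=u(z+\rho y,\rho^2),\qquad Q(z,\rho)=\int_{B(0,R_0)}\nabla w_{z,\rho}\otimes\nabla w_{z,\rho}\,dy,\\
\beta(z,\rho)^2=\rho+\int_{\rho^2/4}^{4\rho^2}\D(z,\tau)\frac{d\tau}\tau.
\end{gather*}
We call $(z,\rho)$ a \emph{$\theta$-flat} pair if $z\in X$, $\rho\leq\theta$, and all points of $X\cap B(z,\rho)$ are $(\theta,\theta\rho)$-central. By (\ref{pinch}), such a pair satisfies $\beta(z,\rho)^2\leq C\theta$ when $\theta$ is small.

\begin{lemma}\label{planes}
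There are $c_1,\theta_0>0$, depending only on $n,N,\Lambda,\lambda_0$, such that the following holds for $\theta\leq\theta_0$. For a $\theta$-flat pair $(z,\rho)$, let $P(z,\rho)$ be the orthogonal projection onto the sum of the eigenspaces of $Q(z,\rho)$ with eigenvalue at most $c_1$. Let $\Pi(z,\rho)=z+P(z,\rho)\R^N$.
\begin{enumerate}
\item $Q(z,\rho)$ has no eigenvalue in $(c_1,2c_1)$, and every point of $\Pi(z,\rho)\cap B(z,100\rho)$ is within distance $\rho/10$ of $X$.
\item If $(z',\rho')$ is also $\theta$-flat, with $\rho'\in\{\rho,2\rho\}$ and $|z-z'|\leq100\rho$, then
\[
|P(z,\rho)-P(z',\rho')|+\rho^{-1}\dist(z',\Pi(z,\rho))\leq C\big(\beta(z,\rho)+\beta(z',\rho')\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence of $\theta_i$-flat pairs $(x_i,\rho_i)$ with $\theta_i\to0$, and pass to a limit as in Lemma \ref{limit}. Then $0\in Y\cap B(0,1)\subset V\subset Y$, and $Y$ is a cone. Hence $Y=V$ is a linear subspace.

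The matrices $Q(x_i,\rho_i)$ converge to a matrix $Q_\infty$ which vanishes on $V$. If $e\perp V$ is a unit vector, then $v(0,1)\geq c_0$ and $v((R_0-1)e,1)\leq c_0/2$. Thus $|\partial_ev(\cdot,1)|\geq c_0/(2R_0)$ somewhere in $B(0,R_0-1)$. Since $\nabla v(\cdot,1)$ is $C$-Lipschitz, we get $\langle Q_\infty e,e\rangle\geq3c_1$, with $c_1>0$ independent of the sequence. Therefore $P(x_i,\rho_i)$ converges to the projection onto $V=Y$, and (1) holds for large $i$ along the subsequence. This proves (1) by contradiction.

For (2), let $\beta=\beta(z,\rho)+\beta(z',\rho')$. Choose $s\in[\rho,2\rho]$ with $\D(z,s^2)+\D(z',s^2)\leq C\beta^2$. Since $\rho\,\partial_\rho w_{z,\rho}(y)=2\Sc_zu(z+\rho y,\rho^2)$, estimate (\ref{key}) gives
\[
\|w_{z,\rho}-w_{z,s}\|_{C^1(B(0,R_0))}+\|w_{z',\rho'}-w_{z',s}\|_{C^1(B(0,R_0))}\leq C\beta.
\]
Put $e=(z'-z)/s$. Then $w_{z',s}=w_{z,s}(\cdot+e)$ and
\[
\partial_ew_{z,s}(y)=2(\Sc_zu-\Sc_{z'}u)(z+sy,s^2).
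\]
By (\ref{key}) again, the $C^1$ norm of $\partial_ew_{z,s}$ on $B(0,R_0+100)$ is at most $C\beta$. It follows that
\[
|Q(z,\rho)-Q(z',\rho')|+|Q(z,\rho)e|\leq C\beta.
\]
Both matrices have the spectral gap $(c_1,2c_1)$, so their spectral projections differ by at most $C\beta$. Finally, $2c_1|e-P(z,\rho)e|\leq|Q(z,\rho)e|$.
\end{proof}

\subsection{Radial paths}
The next lemma lifts to $M$ the straight segments which end at a centre of almost self-similarity. It is important that the constant $C$ does not depend on $K$.

\begin{lemma}[Radial lemma]\label{radial}
For every $K\geq2$ there is $\eta_K>0$, depending also on $n,N,\Lambda,\lambda_0$, with the following property. In a normalized cell, let $z\in B(0,\frac18)$ and $\tau\leq\eta_K$ satisfy
\[
\int_\tau^{2\tau}\D(z,\tau')\frac{d\tau'}{\tau'}\leq\eta_K.
\]
Then every $q\in U$ with $|f(q)-z|\leq K\sqrt\tau$ is joined to some $q'$ by a path $\gamma\subset U$ such that:
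\begin{enumerate}
\item $|f(q')-z|\leq C\sqrt\tau$, and $f(\gamma)$ is within distance $C\sqrt\tau$ of the segment $[f(q),z]$.
\item The $g(-\tau)$-length of $\gamma$ is at most $(K+C\log K)\sqrt\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $U$ put $y=(F_{-\tau}-z)/\sqrt\tau$ and $h=(|y^\perp|-2\Lambda)_+$, and let $\Omega=\{|y|\leq K+2\Lambda+1\}$. We first claim that
\begin{equation}\label{hsmall}
\tau^{-n/2}\int_\Omega h\,d\mu_{-\tau}\to0\qquad\text{as }\eta_K\to0,
\end{equation}
uniformly over the cells and points in the statement.

Take a sequence with $\eta_K\to0$, and choose $\tau'\in[\tau,2\tau]$ with $\D(z,\tau')\to0$. Consider the immersions $(F_{-\tau}-z)/\sqrt\tau$ and $(F_{-\tau'}-z)/\sqrt{\tau'}$ of $U$. They have bounded area ratios and mean curvature at most $\Lambda$, and their boundaries leave every compact set. By Allard's compactness theorem \cite{Allard}, they subconverge to integral varifolds. By (\ref{key}), $w_{z,\sqrt\tau}-w_{z,\sqrt{\tau'}}\to0$ locally uniformly. Thus the weights of the two limits have the same convolution with a Gaussian, and so they agree. An integral varifold is determined by its weight, hence the limits coincide. On the second limit $|y^\perp|\leq2\Lambda$ almost everywhere, by (\ref{typeI}) and because $\D(z,\tau')\to0$. This proves (\ref{hsmall}).

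Let $\psi_s$, $0\leq s\leq\log K$, be the flow on $M$ of the vector field $-(F_{-\tau}-z)^\top$. It does not increase $|F_{-\tau}-z|$, so trajectories which start in $B=B_{-\tau}(q,\sqrt\tau)$ stay in $\Omega\subset U$. Its divergence $-n-\langle H,F_{-\tau}-z\rangle$ is bounded on $\Omega$ in terms of $n,\Lambda,K$. Therefore
\[
\int_B\int_0^{\log K}h\circ\psi_s\,ds\,d\mu_{-\tau}\leq C_K\int_\Omega h\,d\mu_{-\tau}.
\]
By (\ref{area}) and (\ref{hsmall}), if $\eta_K$ is small there is a trajectory starting in $B$ with $\int h\,ds\leq1$. Along it $y'=-y+y^\perp$, and hence
\[
|y(s)-e^{-s}y(0)|\leq2\Lambda+1.
\]
Its length is at most $\sqrt\tau\int|y|\,ds\leq\sqrt\tau\,(|y(0)|+C\log K)$. We also have $|\sqrt\tau\,y(0)-(f(q)-z)|\leq C\sqrt\tau$. We obtain $\gamma$ by first joining $q$ to the starting point with a geodesic of length at most $\sqrt\tau$.
\end{proof}

\section{Distances near the singular time}\label{distances}

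Both theorems will follow from a converse to (\ref{delta_d}).

\begin{proposition}\label{chord}
There are $R$ and $C$, depending only on $n,N,\Lambda,\lambda_0$, such that
\[
d_t(p,q)\leq C\Big(\delta(p,q)+\sqrt{|t|}\Big)
\]
whenever $t\in[-T,0)$ and $\delta(p,q)<\sqrt T/R$.
\end{proposition}

\subsection{Induction on the entropy}
Let $A$ be given by Lemma \ref{dense}, and put
\[
K_0=250A,\qquad\varepsilon=\frac1{24A}.
\]
We will choose small constants $\theta,\sigma,\eta,R^{-1}$, in this order, each depending on the previous ones and on $n,N,\Lambda,\lambda_0$. Until Proposition \ref{chord} is proved, $C$ is independent of these four constants, whereas $C'$ may depend on them.

Fix $t$, and write $d=d_t$ and $\bar r=\sqrt{|t|}$. Let $L(E)$ be the least $L\geq0$ such that $d(p,q)\leq Lr$ whenever
\begin{equation}\label{admissible}
\bar r\leq r\leq\sqrt T/R,\qquad\delta(p,q)<r,\qquad\E(p,Rr)\leq E.
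\end{equation}
This number is at most $\diam(M,d)/\bar r$, so it is finite. It vanishes for $E<c_0$. By Lemma \ref{covering}(1), if we drop the condition $r\geq\bar r$ we still have
\begin{equation}\label{allscales}
d(p,q)\leq L(E)r+C\bar r.
\end{equation}
Our aim is to prove that, for $E\leq\lambda_0$,
\begin{equation}\label{recursion}
L(E)\leq C'\big(1+L(E-\eta)\big)+\tfrac12L(E).
\end{equation}

We abbreviate $L=L(E)$ and $L^-=1+L(E-\eta)$. Fix $p,q,r$ as in (\ref{admissible}). After a translation and a parabolic rescaling, which do not change the function $L(\cdot)$, we may assume that $f(p)=0$ and $r=1/R$. Then $U=U(p,1)$ is a normalized cell of level $E$. All points and paths considered below lie in $U$ and have their images in $B(0,Cr)\subset B(0,\frac1{10})$.

We will use two estimates. First, if $\delta(a,b)<s\leq r/2$, then $U(a,Rs)\subset U$, and so
\begin{equation}\label{short}
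d(a,b)\leq Ls+C\bar r.
\end{equation}
Second, let $\bar r/2\leq\rho\leq r$, and let $\gamma$ be a path from $a$ to $b$ with $\diam f(\gamma)\leq2K_0\rho$. If no interior point of $\gamma$ is $(\eta,\sigma\rho)$-dense, then
\begin{equation}\label{cheap}
d(a,b)\leq C'L^-\rho.
\end{equation}
Indeed, (\ref{allscales}) applies at each interior point, with level $E-\eta$ and radius $\sigma\rho/R$. Hence (\ref{cheap}) follows from Lemma \ref{covering}(2) and the continuity of $d$.

If $\gamma$ does contain $(\eta,\sigma\rho)$-dense points, we apply (\ref{cheap}) to its maximal initial and final pieces which have none in their interiors. This gives $(\eta,\sigma\rho)$-dense points $a',b'\in\gamma$ with
\begin{equation}\label{firsthit}
d(a,a')+d(b',b)\leq C'L^-\rho.
\end{equation}

\begin{definition}
A pair $(x,\rho)$, with $x\in B(0,3r)$ and $\rho\leq r$, is good if:
\begin{enumerate}
\item[(G1)] $\rho\geq\bar r$.
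\item[(G2)] Some $(\eta,\rho)$-dense point has its image in $B(x,10\rho)$.
\item[(G3)] All points of $X\cap B(x,20\rho)$ are $(\theta,\theta\rho)$-central.
\end{enumerate}
\end{definition}

We first show that a segment can be refined through good pairs without increasing the sum of the scales.

\begin{lemma}[Polygon lemma]\label{polygon}
Let $\theta$ be small enough, $\eta\leq c_0/2$ and $r\leq\theta$. Let $a,b\in U$ have images in $B(0,r)$, with $|f(a)-f(b)|\leq r$, and suppose that $a$ is $(\eta,r)$-dense. Then there are points $p_0,\ldots,p_m\in U$ and pairs $(y_k,\rho_k)\in B(0,3r)\times[\bar r/2,r]$, $1\leq k\leq m$, none of them good, such that:
\begin{enumerate}
\item $\sum_k\rho_k=r$.
\item $f(p_{k-1}),f(p_k)\in B(y_k,5\rho_k)$ and $\delta(p_{k-1},p_k)<100A\rho_k$.
\item $|f(p_0)-f(a)|+|f(p_m)-f(b)|\leq C\sqrt\theta\,r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r_j=2^{-j}r$. We will declare certain dyadic subintervals of $[0,1]$ to be active. To each endpoint $\xi$ of an active interval of length $2^{-j}$ we assign a position $x_j(\xi)\in\R^N$. The interval $[0,1]$ is active, with $x_0(0)=f(a)$ and $x_0(1)=f(b)$. An active interval $[\xi,\xi']$ of length $2^{-j}$ is called good if $(x_j(\xi),r_j)$ is good, and terminal otherwise.

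For each endpoint $\xi$ of a good interval of length $2^{-j}$, choose
\[
z_j(\xi)\in X\cap B(x_j(\xi),10r_j)
\]
at which $\beta(\cdot,r_j)$ is at most twice its infimum over this set. Let $x_{j+1}(\xi)$ be the orthogonal projection of $x_j(\xi)$ onto $\Pi(z_j(\xi),r_j)$. The choice is made once for each $j$ and $\xi$, so it is shared by adjacent intervals. The two halves of a good interval $[\xi,\xi']$ are active, and its midpoint receives the position $\frac12(x_{j+1}(\xi)+x_{j+1}(\xi'))$.

We claim that the endpoints of every active interval, taken in either order, satisfy
\begin{equation}\label{inv}
|x_j(\xi)-x_j(\xi')|\leq2r_j,\qquad\dist(x_j(\xi),X)\leq r_j,
\end{equation}
and that those of every good interval satisfy
\begin{equation}\label{move}
|x_{j+1}(\xi)-x_j(\xi)|\leq C\sqrt\theta\,r_j\leq r_j/10.
\end{equation}
These bounds keep all positions in $B(0,3r)$. By (\ref{inv}) and (G3), the points $z_j(\xi)$ exist and the pairs $(z_j(\xi),r_j)$ are $\theta$-flat, so the construction makes sense.

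Clearly (\ref{inv}) holds for $j=0$. Suppose that $I_0\supset\cdots\supset I_j$ are good intervals of successive generations for which it holds. Let $\beta_i$ be the larger of the two numbers $\beta(z_i(\xi),r_i)$ at the endpoints of $I_i$. Put $\beta_{-1}=\sqrt\theta$ and $\alpha_i=\beta_{i-1}+\beta_i\leq C\sqrt\theta$.

We check, successively in $i$, that both endpoint positions of $I_i$ are within distance $C\alpha_ir_i$ of both planes attached to $I_i$. For $i=0$ this is Lemma \ref{planes}(2), since $(f(a),r)$ and $(f(b),r)$ are $\theta$-flat. For $i\geq1$, these positions are convex combinations of two points, one on each plane of $I_{i-1}$. The centres of the four planes of $I_{i-1}$ and $I_i$ are within distance $100r_i$ of each other. By Lemma \ref{planes}(2), the four planes are $C\alpha_ir_i$-close in the relevant ball, as required. In particular (\ref{move}) holds for each $I_i$.

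Let $e=x_i(\xi')-x_i(\xi)$ be the edge corresponding to $I_i$, and let $\nu,\nu'$ be the displacements of its endpoints. Each displacement has length at most $C\alpha_ir_i$ and is normal to one of the two planes. The components of $e$ normal to these planes also have length at most $C\alpha_ir_i$. Therefore
\[
|e+\nu'-\nu|^2\leq|e|^2+C\alpha_i^2r_i^2.
\]
Thus the ratios $\ell_i=|e|/r_i$ satisfy
\begin{equation}\label{pyth}
\ell_{i+1}^2\leq\ell_i^2+C\alpha_i^2,\qquad\ell_0\leq1,
\end{equation}
where $\ell_{j+1}$ refers to either half of $I_j$.

To sum the errors, choose $z\in X$ within distance $r_j$ of an endpoint position of $I_j$. By (\ref{inv}) and (\ref{move}), for every $i\leq j$ the point $z$ is within distance $4r_i$ of both endpoint positions of $I_i$. It was therefore a competitor in each choice of a centre, and $\beta_i\leq2\beta(z,r_i)$. By (G3), $z$ is $(\theta,\theta r_j)$-central. Applying (\ref{pinch}) at this single point gives
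\[
\sum_{i=0}^j\beta_i^2\leq Cr+C\int_{r_j^2/4}^{4r^2}\D(z,\tau)\frac{d\tau}{\tau}\leq C\theta.
\]
Hence (\ref{pyth}) gives $\ell_{j+1}^2\leq1+C\theta\leq4$. The three new positions are within distance $C\sqrt\theta\,r_j$ of a plane of $I_j$. By Lemma \ref{planes}(1), they are within distance $r_j/5\leq r_{j+1}$ of $X$. This proves the claim.

By (G1) the process stops, and the terminal intervals form a partition $0=\xi_0<\cdots<\xi_m=1$. If $[\xi_{k-1},\xi_k]$ has length $2^{-j}$, put $y_k=x_j(\xi_{k-1})$ and $\rho_k=r_j\geq\bar r/2$. Then (1) holds. Choose $p_k\in U$ so that $f(p_k)$ is a point of $X$ nearest to the last position assigned to $\xi_k$. By (\ref{move}), a vertex moves by at most $C\sqrt\theta\,r_j$, and by at most $r_j/5$, from generation $j$ onwards. Since $f(a),f(b)\in X$, this gives (3). Together with (\ref{inv}), it also gives the first part of (2).

Finally, there is an $(\eta,2\rho_k)$-dense point whose image is within distance $30\rho_k$ of both $f(p_{k-1})$ and $f(p_k)$. It is provided by (G2) for the parent interval, or it is $a$ if $[0,1]$ is terminal. Lemma \ref{dense}(2) gives $\delta(p_{k-1},p_k)\leq64A\rho_k$.
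\end{proof}

We now fix $\theta$ so that Lemma \ref{polygon} holds, and so that the right hand side of its part (3) is at most $r/(16A)$. It remains to cross the pairs which are not good.

\begin{lemma}[Detour lemma]\label{detour}
The constants $\sigma,\eta,R$ can be chosen so that the following holds. Suppose that $(x,\rho)\in B(0,3r)\times[\bar r/2,r]$ is not good. If $a,b\in U$ have images in $B(x,5\rho)$ and $\delta(a,b)<100A\rho$, then
\[
d(a,b)\leq C'L^-\rho+\tfrac14L\rho.
\]
\end{lemma}

\begin{proof}
If (G1) fails, this follows from Lemma \ref{covering}(1). In the rest of the proof, dense means $(\eta,\sigma\rho)$-dense.

Let $a'$ be dense and let $o\in U$ satisfy $|f(o)-f(a')|\leq K_0\rho$. Lemma \ref{dense}(1) gives a central point $z$ within distance $A\sigma\rho$ of $f(a')$. If $\eta$ and $R^{-1}$ are small in terms of $\sigma$, then by (\ref{pinch}) we can apply Lemma \ref{radial}, with $\sqrt\tau=\sigma\rho$ and $K=K_0/\sigma+A$. We obtain a path from $o$ whose image stays within distance $C_2\sigma\rho$ of $[f(o),f(a')]$, and ends within that distance of $f(a')$. Here $C_2$ does not depend on $\sigma$, so we may assume that $(1+C_2)\sigma<\varepsilon/8$.

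Say that $o$ \emph{sees} $a'$ if every dense point whose image is within distance $C_2\sigma\rho$ of $[f(o),f(a')]$ has its image in $B(f(a'),\varepsilon\rho)$. In that case, follow the path up to its first point $o'$ with $|f(o')-f(a')|\leq\varepsilon\rho$. Estimate (\ref{cheap}) applies to this piece. By Lemma \ref{dense}(2), $\delta(o',a')<3A\varepsilon\rho=\rho/8$. Using (\ref{short}), we conclude that
\begin{equation}\label{sees}
d(o,a')\leq C'L^-\rho+\tfrac18L\rho\qquad\text{if $o$ sees $a'$}.
\end{equation}

Now take a path from $a$ to $b$ whose image has diameter less than $100A\rho$. By (\ref{cheap}) we may assume that it contains a dense point.

\emph{Suppose that (G2) fails.} Let $h$ be the infimum of the distances from $x$ to the images of dense points. Then $10\rho\leq h\leq(100A+5)\rho$. Choose a dense point $a'$ with $|f(a')-x|\leq h+\sigma\rho$. We claim that $a$ sees $a'$. Otherwise the image of some dense point lies outside $B(f(a'),\varepsilon\rho)$, and within distance $C_2\sigma\rho$ of a point
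\[
y=(1-\kappa)f(a')+\kappa f(a),\qquad0\leq\kappa\leq1.
\]
Then $2h\kappa\geq|y-f(a')|\geq\varepsilon\rho/2$. Since $|f(a)-x|\leq h/2$, we get
\[
|y-x|+C_2\sigma\rho\leq h+(1+C_2)\sigma\rho-\kappa h/2<h,
\]
contrary to the definition of $h$. In the same way $b$ sees $a'$, and (\ref{sees}) gives the result.

\emph{Suppose that (G3) fails.} Then there is $o\in U$ with $|f(o)-x|<20\rho$ and
\begin{equation}\label{lowpoint}
u(f(o),\theta^2\rho^2)<E-\theta.
\end{equation}
Choose dense points $a',b'$ on the path as in (\ref{firsthit}). By (\ref{sees}), it suffices to show that $o$ sees both of them.

We claim that this holds for all sufficiently small $\sigma$, whenever $\eta,R^{-1}\leq\sigma$. If not, there is a sequence of flows and configurations with $\sigma\to0$ in which $o$ does not see $a'$, say. Apply Lemma \ref{limit} with base points $f(a')$ and scales $\rho$, and let $y$ be a limit of $\rho^{-1}(f(o)-f(a'))$. By Lemma \ref{dense}(1), the spine $V$ contains $0$ and a point of the segment $[0,y]$ of norm at least $\varepsilon$. Since $V$ is affine, $y\in V$. This contradicts (\ref{lowpoint}), because $\theta$ is fixed.

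We therefore fix $\sigma$ first, and then choose $\eta$ and $R^{-1}$ small enough for the application of Lemma \ref{radial} above.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chord}]
Join $p$ to $q$ by a path whose image has diameter less than $r$. If it contains no $(\eta,\sigma r)$-dense point, then $d(p,q)\leq C'L^-r$ by (\ref{cheap}). Otherwise (\ref{firsthit}) gives $(\eta,\sigma r)$-dense points $a,b$ on the path with
\[
d(p,a)+d(b,q)\leq C'L^-r.
\]
Apply Lemma \ref{polygon} to $a$ and $b$. By Lemma \ref{dense}(2) and the choice of $\theta$ and $\sigma$, both $\delta(a,p_0)$ and $\delta(p_m,b)$ are less than $r/8$. Hence (\ref{short}) gives
\[
d(a,p_0)+d(p_m,b)\leq\tfrac14Lr+Cr.
\]
Since $\sum_k\rho_k=r$, Lemma \ref{detour} gives
\[
d(p_0,p_m)\leq C'L^-r+\tfrac14Lr.
\]
In all cases $d(p,q)\leq(C'L^-+\frac12L)r$, which proves (\ref{recursion}).

As $L(E)$ is finite, we deduce that $L(E)\leq2C'(1+L(E-\eta))$. After at most $\lambda_0/\eta+1$ steps the level drops below $c_0$, where $L$ vanishes. Thus $L(\lambda_0)$ is bounded in terms of $n,N,\Lambda,\lambda_0$, independently of $t$. The proposition now follows from (\ref{allscales}).
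\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assumptions persist if we start the flow at time $s$, so we may take $s=-T$. Cut a minimizing $g(-T)$-geodesic from $p$ to $q$ into at most $1+d_{-T}(p,q)/\sqrt T$ pieces of length at most $\sqrt T$. By (\ref{delta_d}), the image under $f$ of each piece has diameter at most $C\sqrt T$. Apply Lemma \ref{covering}(2) at the scale $\sqrt T/R$, where Proposition \ref{chord} allows $\ell=C\sqrt T$. It shows that the endpoints of each piece are at $d_t$-distance at most $C\sqrt T$. Summing gives (\ref{main_est}).
\end{proof}

\subsection{The limit space}
At a fixed point and at small scales, the constant in Proposition \ref{chord} can be taken close to one.

\begin{lemma}\label{sharp}
For every $p\in M$ and $K\geq2$ there is $\tau(p,K)>0$ such that
\[
d_{-\tau}(p,q)\leq(K+C\log K)\sqrt\tau
\]
whenever $\tau\leq\tau(p,K)$ and $\delta(p,q)\leq K\sqrt\tau$.
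\end{lemma}

\begin{proof}
By (\ref{mono_cell}), the limit $\vartheta(r)=\lim_{\tau\to0}\Theta_{U(p,r)}(f(p),\tau)$ exists, and it is non-decreasing in $r$. Choose $r\leq\sqrt T$ with $\vartheta(r)\leq\inf\vartheta+c_0/4$, and rescale so that $U=U(p,r)$ is a normalized cell of level $\lambda_0$.

For small $\tau$ we have $\Theta_U(f(p),\tau)<\inf\vartheta+c_0/2$. Hence Lemma \ref{sheet} applies at $p$, with $z=f(p)$, $W=U$ and $\tau'$ sufficiently small. It shows that, for small $\tau$,
\begin{equation}\label{pointsheet}
q'\in U,\quad|f(q')-f(p)|\leq\sqrt\tau\quad\Longrightarrow\quad\delta(p,q')\leq4A_0\sqrt\tau.
\end{equation}

By (\ref{mono}), $\D(f(p),\tau)/\tau$ is integrable near $0$. Also $q\in U$ once $K\sqrt\tau<1$. So for small $\tau$, Lemma \ref{radial} gives $q'\in U$ with $d_{-\tau}(q,q')\leq(K+C\log K)\sqrt\tau$ and $|f(q')-f(p)|\leq C\sqrt\tau$. By (\ref{pointsheet}), applied at the scale $C\sqrt\tau$, and Lemma \ref{covering}(1), we have $d_{-\tau}(q',p)\leq C\sqrt\tau$.
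\end{proof}

\begin{proof}[Proof of Theorem \ref{convergence}]
The functions $d_t$ are uniformly bounded by Theorem \ref{main}. By Proposition \ref{chord} and the continuity of $\delta$, they are equicontinuous along any sequence $t_i\to0$. So a subsequence converges uniformly to a pseudo-distance $d_\infty$. We have $\delta\leq d_\infty$ by (\ref{delta_d}), and $d_\infty\leq C\delta$ where $\delta<\sqrt T/R$. Thus $d_\infty$ is a metric on $Z$, and $(Z,d_\infty)$ is the Gromov--Hausdorff limit along this subsequence. As a compact limit of length spaces it is geodesic, see \cite{BBI}. Since $\delta\leq d_\infty$, it follows that $d_0\leq d_\infty$.

For the opposite inequality, let $\gamma:[0,\ell]\to Z$ be a curve from the class of $p$ to the class of $q$ which is $1$-Lipschitz for $\delta$. For two points of $Z$, let $\hat d_t$ be the maximum of $d_t$ over their representatives. This is an upper semicontinuous function. Changing representatives changes $d_t$ by at most $C\sqrt{|t|}$.

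Fix $K\geq2$ and put $h=K\sqrt{|t|}$, with $|t|$ small. Subdivide $[0,\ell]$ with step $h$, and average over the position of the first point in $[0,h)$. Estimating the two end pieces by Proposition \ref{chord}, we obtain
\[
d_t(p,q)\leq Ch+\int_0^{\ell-h}\frac{\hat d_t(\gamma(s),\gamma(s+h))}{h}\,ds.
\]
The integrand is bounded by $C$, again by Proposition \ref{chord}. By Lemma \ref{sharp}, for each fixed $s$ its upper limit as $t\to0$ is at most $1+CK^{-1}\log K$. Applying Fatou's lemma and then letting $K\to\infty$ gives $d_\infty(p,q)\leq\ell$.

Hence $d_\infty=d_0$. The limit is independent of the subsequence, so $d_t\to d_0$ uniformly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol}]
A Type I bound on the second fundamental form implies (\ref{typeI}), so Theorems \ref{main} and \ref{convergence} apply. By (\ref{delta_d}), $f$ descends to a $1$-Lipschitz map from $(Z,d_0)$ onto $f(M)$. The images of minimizing geodesics are the required curves.
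\end{proof}

\end{document}
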